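\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}

\title{Bipartite matching with delays admits\\
an $\tilde O(\log^{5/6} n)$-competitive algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
\noindent We give a randomized algorithm for min-cost bipartite perfect matching with delays that is $O(\log^{5/6}n\,\log\log n)$-competitive on every $n$-point metric space. This improves on the $O(\log n)$ ratio known since 2016, and shows that the problem is strictly easier than its non-bipartite counterpart.
\end{abstract}

\section{Matching with delays, between two sides}
In \emph{min-cost bipartite perfect matching with delays}~\cite{Ashlagi17,ACK16} requests appear over time at the points of a known $n$-point metric space $(X,d)$. Half of them are positive and half negative. An online algorithm may at any time pair two waiting requests of opposite signs, paying their distance plus the time each has waited, and it must eventually pair them all. A randomized algorithm is \emph{$c(n)$-competitive} if, on every input fixed in advance, its expected cost is at most $c(n)$ times the optimal offline cost $\OPT$.

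The problem captures a basic dilemma of two-sided markets, such as that of a dispatcher who can send a distant driver now or hope that a closer one turns up. It is the two-sided version of a problem of Emek, Kutten and Wattenhofer~\cite{EKW16}, in which any two requests can be paired. The bipartite version was initially regarded as arguably the harder one~\cite{ACK16}.

The best known ratio in terms of $n$ is $O(\log n)$. It is obtained by embedding the space into a random tree~\cite{Ashlagi17,ACK16}, a step whose distortion cannot be improved. A second line of work gives deterministic algorithms whose ratios depend on the number $m$ of requests. These were polynomial~\cite{AJF20,BKLS18,Kuo24} until a recent $O(\log m)$ bound~\cite{Kuo26}; the non-bipartite problem has followed a similar course~\cite{Ahmadian26,DW26}.

The best known lower bound is $\Omega(\sqrt{\log n/\log\log n})$, and holds on a line~\cite{Ashlagi17}. For the non-bipartite problem the same paper proves $\Omega(\log n/\log\log n)$, which nearly closes that case. Whether the bipartite ratio is also $\log^{1-o(1)}n$ has remained open (see~\cite{Ahmadian26,Kuo26} for recent accounts of the gap). We show that it is not. We do not determine the exact exponent for general spaces, which now lies between $1/2$ and $5/6$; for spaces of bounded doubling dimension our proof gives the optimal exponent $1/2$.

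\section{An $\tilde O(\log^{5/6} n)$-competitiveness bound}
Our starting point is the lower bound of Peserico and Scquizzato for online matching on the line~\cite{PS21}. Their adversary injects independent randomness at each of $\log n$ scales. Every scale is felt in full by the algorithm, but the contributions of different scales largely cancel in the offline cost. We hand this device to the algorithm, which perturbs its costs with a sum of independent random potentials, one per scale. Each potential breaks the near-ties at its own scale, and cancellation keeps their sum from distorting any cost by more than a constant factor.

A request $v$ has a sign $\sigma_v=\pm1$ and occupies a point $(x_v,t_v)$ of $X\times\mathbb R$, which we equip with the distance $D(u,v)=d(x_u,x_v)+|t_u-t_v|$. Edges join requests of opposite signs. Matchings need not be perfect, and a request not covered by a matching is \emph{free} in it. Functions of edges or requests extend to sets by summation, and ties are broken by fixed rules. We have $\OPT=D(M)$ for a shortest perfect matching $M$. Let $\opt(v)$ be the length of the edge of $M$ at $v$, so that $\sum_v\opt(v)=2\,\OPT$.

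Let $L$ be the least power of $2$ exceeding both $\log_2n$ and a large absolute constant. For $j\in\mathbb Z$ let $\tau_j=2^j$, $s_j=\tau_j/L$, and
\[
H_j=\{x\in X:\ |B(x,40\tau_j)|\ge 2|B(x,7\tau_j)|\},
\]
where $B$ denotes closed balls in $X$. Only finitely many $H_j$ are nonempty. A point $x$, or a request at $x$, is \emph{$j$-active} if $d(x,H_j)\le6\tau_j$. In that case $|B(x,64\tau_j)|/|B(x,\tau_j)|\ge2$. The product of these ratios over all $j$ is at most $n^6$, so \emph{every point is $j$-active for at most $6L$ values of $j$}.

Our algorithm ALG first draws the bounded random function $S$ on $X\times\mathbb R$ given by Lemma~\ref{lem:noise}, and sets
\[
\psi(v)=\inf_{w\in X\times\mathbb R}\bigl(S(w)+D(v,w)/2\bigr),\qquad
c(uv)=D(u,v)+\sigma_u\psi(u)+\sigma_v\psi(v).
\]
Since $\psi$ is $\frac12$-Lipschitz, $D/2\le c\le3D/2$. Lemma~\ref{lem:noise} also gives a number $\mu=O(1/\sqrt L)$. We let $\gamma=\mu/C_0$ for a large absolute constant $C_0$, and take $L\ge130\,C_0$. The \emph{age} of $v$ at time $t$ is $a_v=\max(t-t_v,0)$.

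ALG keeps a tentative matching $J$ of the arrived requests, initially empty, with potential
\[
\Phi=c(J)+2\gamma\sum_{v\text{ free in }J}a_v.
\]
A \emph{flip} replaces $J$ with a matching $J\triangle P$, where $P$ is an alternating path of arrived requests, with ends $u,v$. ALG performs a flip whenever it lowers $\Phi$ by more than $\gamma d(x_u,x_v)$, or by exactly that amount while reducing the number of free requests. At any instant this process terminates. Between arrivals it can resume only at a root of one of finitely many nonconstant linear functions of $t$, so there are finitely many flips. In the end no request is free, since an edge between two free requests would eventually be flipped.

ALG turns $J$ into actual pairs by means of tokens. Each waiting request holds a black token of its own sign, and each arrived request free in $J$ holds a white token of the opposite sign. Tokens are linked in pairs of opposite signs, starting with the two tokens of each new request. If a flip frees both its ends, we link their new white tokens. If it covers one end and frees the other, we move the white token. If it covers both, we delete their white tokens and, unless these were linked together, link their former partners. Whenever two black tokens are linked, ALG pairs their requests and deletes the tokens.

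Lemma~\ref{lem:noise} constructs the perturbation. Lemma~\ref{lem:cost} reduces the cost of ALG to the number of certain long alternating paths that are nearly tied. Lemmas~\ref{lem:gap}--\ref{lem:probe} show that, once the randomness of one scale is redrawn, long paths at that scale carry a large reduced cost, while the reduced cost available over all scales is small. Lemma~\ref{lem:count} uses this to count the paths.

Several ingredients are borrowed. Tentative matchings guide the algorithms of~\cite{Kuo24,Kuo26,Raghvendra16}, and slow growth with age appears in~\cite{Ahmadian26}. Perturbing costs to stabilize an optimum is the idea of~\cite{KV05,MVV87}. We build random functions from padded partitions as in~\cite{Rao99}, telescope ball sizes as in~\cite{FRT04}, and smooth functions in the spirit of~\cite{LN05}.

\begin{lemma}\label{lem:noise}
There are numbers $\mu,\Gamma$, sets $Z_j\subseteq X$, and independent random functions $\xi_j$ on $X\times\mathbb R$, vanishing when $H_j=\emptyset$, such that the following hold with $p_j=\mu s_j$ and $S=\sum_j\xi_j$.
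\begin{enumerate}
\item[(a)] $|\xi_j|\le32p_j$.
\item[(b)] If $d(x_u,H_j)\le3\tau_j$, $x_u\notin Z_j$ and $D(u,v)\ge s_j$, then for every real $b$ we have $\Pr[\,|b+\xi_j(u)-\xi_j(v)|\ge6p_j\,]\ge1/36$.
\item[(c)] Every point is within $s_j/64$ of $Z_j$ for at most $\Gamma$ values of $j$.
\item[(d)] Call $v$ \emph{steep} if $|S(w)-S(v)|>D(v,w)/100$ for some $w\in X\times\mathbb R$. Every $v$ is steep with probability at most $1/L$.
\end{enumerate}
One can take $1/\mu=\Theta(L^{5/6})$ and $\Gamma=O(L^{5/6}\sqrt{\log L})$. If $X$ has bounded doubling dimension, one can take $1/\mu=\Theta(\sqrt{L\log L})$ and $\Gamma=0$.
\end{lemma}
\begin{proof}
\emph{Partitions.} By~\cite[Lemma 3.1]{MN07}, for every $\Delta>0$ there is a random partition of $X$ into clusters of diameter at most $\Delta$ such that, for all $x$ and $0<r\le\Delta/8$, the ball $B(x,r)$ lies in one cluster with probability at least $(|B(x,\Delta/8)|/|B(x,\Delta)|)^{16r/\Delta}$. Draw one for each $j$, with $\Delta=s_j/4$, and set
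\[
\delta=\frac{L^{1/6}}{\sqrt{\log L}},\quad r_j=\frac{s_j}{64\delta},\quad
Z_j=\{x:|B(x,s_j/4)|>2^\delta|B(x,s_j/32)|\}.
\]
If $x\notin Z_j$, then $B(x,r_j)$ lies in one cluster with probability at least $1/2$. If $d(x,Z_j)\le s_j/64$, then $|B(x,s_j/2)|>2^\delta|B(x,s_j/64)|$, so telescoping gives (c) with $\Gamma=5L/\delta$. In bounded doubling dimension we use instead the partitions of~\cite{GKL03}, which give the same diameter and padding guarantees with $\delta\ge1$ a constant and $Z_j=\emptyset$.

Select independently, with probability $1/2$, each cluster having a point within $3\tau_j$ of $H_j$. Let $F_j(x)$ be the minimum of $r_j$ and the distance from $x$ to the union of all unselected clusters (infinite if there are none). The function $F_j$ is $1$-Lipschitz.

\emph{Smoothing.} Random signs make the $F_j$ cancel on any fixed pair of points, but (d) requires cancellation in all directions at once. We therefore smooth them. Let $\lambda=\sqrt L$ and
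\[
g_{i,x}(z)=\frac{e^{-\lambda d(x,z)/r_i}}{K_i(x)},\qquad
m_i(x)=\sum_zg_{i,x}(z)\frac{d(x,z)}{r_i},
\]
where $K_i(x)\in[1,n]$ makes $g_{i,x}$ a distribution on $X$. Jensen's inequality gives $K_{i+1}(x)/K_i(x)\ge e^{\lambda m_i(x)/2}$, hence
\begin{equation}\label{eq:mass}
\textstyle\sum_im_i(x)\le2L/\lambda\qquad\text{for every }x.
\end{equation}
Let $q_{i,x}(z)=g_{i,x}(z)\max(1-d(x,z)/r_i,0)$ and
\[
T_iF(x)=F(x)+\sum_zq_{i,x}(z)\bigl(F(z)-F(x)\bigr),\qquad
f_j=\frac1k\sum_{i=j-k}^{j-1}T_iF_j.
\]
Here $k=\lceil L^{2/3}\rceil$ in general, and $k=L$ in the doubling case. As $T_iF(x)$ is an average of $F$ over $B(x,r_i)$, we have $0\le f_j\le r_j$ and $|f_j-F_j|\le r_j/k\le r_j/4$. Both $F_j$ and $f_j$ vanish on $B(x,r_j)$ unless $x$ is $j$-active.

Draw independent uniform $\epsilon_j\in\{\pm1\}$, $\theta_j\in[0,2\pi]$ and $\omega_j\in[0,2\pi/s_j]$, and note that $\omega_j\le1/r_j$. For a number $\alpha$ fixed below, let
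\[
h_j(t)=\cos(\omega_jt+\theta_j),\qquad\xi_j(x,t)=\alpha\epsilon_jf_j(x)h_j(t),\qquad\mu=\frac{\alpha}{2048\,\delta}.
\]
Then $\alpha r_j=32p_j$, which gives (a).

\emph{Proof of (b).} As a function of $\theta_j$, the difference $(\xi_j(u)-\xi_j(v))/\alpha$ is a sinusoid whose amplitude is at least $f_j(x_u)-f_j(x_v)$, and at least $f_j(x_u)|\sin(\omega_j(t_u-t_v))|$. If $d(x_u,x_v)\ge s_j/2$, then $F_j(x_u)=r_j$ and $F_j(x_v)=0$ with probability at least $1/8$. Otherwise $|t_u-t_v|\ge s_j/2$. Then $F_j(x_u)=r_j$ with probability at least $1/4$, and independently the sine has modulus at least $1/2$ with probability at least $1/3$. In both cases the amplitude is at least $3r_j/8$ with probability at least $1/12$. Given this, $|\xi_j(u)-\xi_j(v)|\ge3\alpha r_j/16=6p_j$ for at least two thirds of the phases. For at least one of the two signs $\epsilon_j$, adding $b$ does not decrease the modulus.

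\emph{Proof of (d).} Fix $v=(x,t)$ and condition on everything but the signs. Let $w=(x',t')$, $\ell=D(v,w)>0$ and $\rho=d(x,x')$. Then $(S(w)-S(v))/\alpha=\Sigma_1+\Sigma_2$, where
\[
\Sigma_1=\sum_j\epsilon_jf_j(x')\bigl(h_j(t')-h_j(t)\bigr),\qquad
\Sigma_2=\sum_j\epsilon_jh_j(t)\bigl(f_j(x')-f_j(x)\bigr).
\]
We bound both for all $w$ at once, outside at most three events of probability at most $1/(3L)$ each.

The terms of $\Sigma_1$ with $r_j<\ell$ contribute $O(\ell)$. The others vanish unless $x$ is $j$-active. By Taylor's formula and $|f_j(x')-f_j(x)|\le\ell+2r_j/k$, each of them equals
\[
\epsilon_jf_j(x)h_j'(t)(t'-t)+O(\ell^2/r_j+\ell/k).
\]
The errors add up to $O(\ell L/k)$. The sequence $\epsilon_jf_j(x)h_j'(t)$ has at most $6L$ nonzero terms, all in $[-1,1]$. By Hoeffding's inequality, all its tail sums are $O(\sqrt{L\log L})$ outside a first event. Then $|\Sigma_1|=O(\ell\sqrt{L\log L})$.

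For $\Sigma_2$ assume $\rho>0$. The function $G_i=\sum_{j=i+1}^{i+k}\epsilon_jh_j(t)F_j$ is $k$-Lipschitz, and $\Sigma_2=\frac1k\sum_i(T_iG_i(x')-T_iG_i(x))$. Moreover
\begin{align*}
T_iG_i(x')-T_iG_i(x)={}&\Bigl(1-\sum_zq_{i,x'}(z)\Bigr)\bigl(G_i(x')-G_i(x)\bigr)\\
&+\sum_z\bigl(q_{i,x'}(z)-q_{i,x}(z)\bigr)\bigl(G_i(z)-G_i(x)\bigr),
\end{align*}
and the first term has modulus at most $m_i(x')k\rho$. Let $i_0$ be the least $i$ with $r_i\ge\lambda\rho$. The ratio $g_{i,x'}/g_{i,x}$ lies between $e^{\pm2\lambda\rho/r_i}$, so $|q_{i,x'}-q_{i,x}|\le8(\lambda\rho/r_i)g_{i,x}$ for $i\ge i_0$. By~\eqref{eq:mass}, these indices contribute at most $\rho(2\sqrt L+\Xi)$ to $|\Sigma_2|$, where
\[
\Xi=\frac{8\lambda}{k}\sum_i\frac1{r_i}\sum_zg_{i,x}(z)\,|G_i(z)-G_i(x)|
\]
does not depend on $w$. For $q\ge2$, Khintchine's inequality gives $\|G_i(z)-G_i(x)\|_q\le\sqrt{qk}\,d(x,z)$, so $\|\Xi\|_q\le16L\sqrt{q/k}$ by~\eqref{eq:mass}. Taking $q=\log_2(3L)$, Markov's inequality gives $\Xi=O(L\sqrt{(\log L)/k})$ outside a second event.

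For $i<i_0$ we replace $T_iG_i$ with $G_i$, which changes $\Sigma_2$ by at most $2\sum_{i<i_0}r_i\le4\lambda\rho$. These indices then contribute
\[
\textstyle\sum_j\zeta_j\epsilon_jh_j(t)\bigl(F_j(x')-F_j(x)\bigr),
\]
with weights $\zeta_j\in[0,1]$ that are determined by $i_0$ and vanish for $j\ge i_0+k$. The terms with $j\le i_0-k$ add up to at most $2r_{i_0-k}=O(\rho)$ in modulus. Let $\Sigma_3$ be the sum of those with $|j-i_0|<k$. Clearly $|\Sigma_3|\le2k\rho$, which is enough in general.

In the doubling case we bound $\Sigma_3$ better. If $x$ is not $j$-active for any $j$ with $|j-i_0|<k$, only terms with $r_j<\rho$ survive, and $|\Sigma_3|\le2\rho$. This leaves $O(L^2)$ values of $i_0$. For each of them $x'$ ranges over the annulus $r_{i_0}/(2\lambda)<\rho\le r_{i_0}/\lambda$, on which $\Sigma_3$ is $2L$-Lipschitz. The annulus has an $r_{i_0}/(\lambda L)$-net of size $L^{O(1)}$. Hoeffding's inequality on all these nets gives $|\Sigma_3|=O(\rho\sqrt{L\log L})$ outside a third event.

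Altogether $|\Sigma_1+\Sigma_2|\le\kappa\ell$, with $\kappa=\Theta(L^{2/3}\sqrt{\log L})$ in general and $\kappa=\Theta(\sqrt{L\log L})$ in the doubling case. The choice $\alpha=1/(100\kappa)$ gives (d) and the stated values of $\mu$.
\end{proof}

Call a matching $A$ \emph{optimal for penalties} $b_v\ge0$ if it minimizes $c(A)+\sum_{v\text{ free}}b_v$ among all matchings of the whole input. For a path or cycle $P$ alternating with respect to $A$, and a function $f$ on edges, write $f_A(P)=f(P\cap A)-f(P\setminus A)$. Given an alternating path, we can discard its end edges outside the matching and flip the rest, which frees at most two requests. Hence, for an optimal $A$ and for the matching $J_t$ held by ALG after the flips at time $t$,
\begin{equation}\label{eq:swap}
c_A(P)\le2\max_{v\in P}b_v,\qquad
c_{J_t}(P)\le4\gamma\max_{v\in P}a_v+\gamma\operatorname{diam}_D(P).
\end{equation}

Let $I_t$ be optimal for the penalties $\gamma a_v$ at time $t$. We choose it to cover only arrived requests, which is possible because $c(uv)\ge a_u/2\ge\gamma(a_u+a_v)$ if $t_v>t$. Let $\nu(t)$ be the number of arrived requests free in $I_t$. A \emph{$j$-path} is a path component of $J_t\triangle I_t$ whose ends $u,v$ are both free in $J_t$ and satisfy $16\tau_j\le d(x_u,x_v)<32\tau_j$. Let $N_j(t)$ be the number of $j$-paths.

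\begin{lemma}\label{lem:cost}
The cost of ALG is at most $3\int(\nu(t)+2\sum_jN_j(t))\,dt$, and $\int\nu(t)\,dt\le3\,\OPT/(2\gamma)$. Every $j$-path at time $t$ has an end in $H_j\times[t-32\tau_j,t]$.
\end{lemma}
\begin{proof}
Let $\varphi(t)$ be the number of arrived requests free in $J_t$. Every black token is linked to a white one, so the total waiting time is at most $\int\varphi$. A flip with ends $u,v$ increases the total $d$-length of the links by at most $d(x_u,x_v)$, and lowers $\Phi$ by at least $\gamma d(x_u,x_v)$. Otherwise $\Phi$ grows at rate $2\gamma\varphi$; it starts at $0$ and is never negative. So the distances paid add up to at most $2\int\varphi$, and the total cost is at most $3\int\varphi$.

Let $P$ be a path component of $J_t\triangle I_t$ with both ends $u,v$ free in $J_t$. Considering its flip in $J_t$ and in $I_t$ gives
\[
2\gamma(a_u+a_v)-\gamma d(x_u,x_v)\le c_{I_t}(P)\le\gamma(a_u+a_v),
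\]
so $a_u+a_v\le d(x_u,x_v)$. Unless $t$ is an arrival time, this distance is positive and $P$ is a $j$-path for some $j$. Every other request counted by $\varphi(t)$ is free in $I_t$ too, or is joined by a path component to an arrived request free only in $I_t$. Thus $\varphi\le\nu+2\sum_jN_j$ almost everywhere.

The ends of a $j$-path have age below $32\tau_j$. The balls of radius $7\tau_j$ around them are disjoint, and both lie within $40\tau_j$ of either end. So the center of the smaller one is in $H_j$.

Finally, the value minimized by $I_t$ is continuous and piecewise linear in $t$, with derivative $\gamma\nu(t)$ almost everywhere. It stays between $0$ and $c(M)\le\frac32\OPT$.
\end{proof}

Now fix $j$ with $H_j\ne\emptyset$, and write $\tau,s,p$ for $\tau_j,s_j,p_j$. Define $S',\psi',c'$ like $S,\psi,c$, but with $\xi_j$ replaced by an independent copy $\xi_j'$. By Lemma~\ref{lem:noise}(a), $|\psi-\psi'|\le64p$. Let $V(b)$ and $V'(b)$ be the optimal values, under $c$ and $c'$, when all penalties equal $b$. By linear programming duality for bipartite matching there are numbers $y_v\le p$ with $\sum_vy_v=V'(p)$ and nonnegative \emph{reduced costs}
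\[
\bar c(uv)=c'(uv)-y_u-y_v.
\]
Also $y_v\ge-p$, since a smaller value could be raised. We can equally write $\bar c(uv)=c(uv)-\hat y_u-\hat y_v$, where $\hat y_v=y_v+\sigma_v(\psi(v)-\psi'(v))$ and $|\hat y_v|\le65p$. The terms of interior requests cancel along an alternating path $P$, so
\begin{equation}\label{eq:alt}
|\bar c_A(P)-c'_A(P)|\le2p,\qquad|\bar c_A(P)-c_A(P)|\le130p\le\gamma\tau.
\end{equation}
On an alternating cycle both differences are zero.

Let $J^*$ be optimal, under $c$, for the uniform penalty $\mu\tau=Lp$. Let $U$ be its set of free requests, and let $W_j=\bar c(J^*)+\mu\tau|U|$.

\begin{lemma}\label{lem:gap}
$\sum_j\E W_j\le3\,\OPT\log_2L$.
\end{lemma}
\begin{proof}
Since $L\ge130$,
\[
V(Lp)=\bar c(J^*)+\sum_v\hat y_v+\sum_{v\in U}(Lp-\hat y_v)\ge\frac{W_j}2+\sum_v\hat y_v.
\]
As $\psi$ and $\psi'$ have the same law, $\E\sum_v\hat y_v=\E V'(p)=\E V(p)$. Hence $\E W_j\le2\,\E[V(p_{j+\log_2L})-V(p_j)]$. The function $V$ is nondecreasing with values in $[0,\frac32\OPT]$, so the sum telescopes to the claimed bound.
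\end{proof}

For a set $Y$ of requests, let $Y^r$ be the set of requests within $D$-distance $r$ of $Y$, and let $A[Y]$ be the set of edges of $A$ with at least one end in $Y$.

\begin{lemma}\label{lem:local}
If $A$ is optimal for some penalties and $r\ge8p$, then every set $Y$ satisfies $D(A[Y])\le4\,\bar c(A[Y^r])+7\,\opt(Y^r)$.
\end{lemma}
\begin{proof}
Consider the multigraph formed by $A$ and $M$ on $Y^r$. Let $C$ be the vertex set of a component that meets $Y$, and put $\ell_A=D(A[C])$ and $\ell_M=D(M[C])$. If no edge of $A$ or $M$ leaves $C$, replacing $A[C]$ with $M[C]$ frees no request. So $c(A[C])\le c(M[C])$, and $\ell_A\le3\ell_M$.

Otherwise some edge leads from $C$ out of $Y^r$. Then $\ell_A+\ell_M>r\ge8p$, and the component is a path, possibly a single request. Its free requests and its leaving edges number two in all. Evaluating $\sum_{v\in C}y_v$ once along $A$ and once along $M$ therefore gives
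\[
c'(A[C])-\bar c(A[C])\le c'(M[C])+2p.
\]
Thus $\ell_A/2\le\bar c(A[C])+3\ell_M/2+(\ell_A+\ell_M)/4$, that is, $\ell_A\le4\,\bar c(A[C])+7\ell_M$. Sum over the components.
\end{proof}

Let $\beta_j(v)=(1/L+\mu)\,\opt(v)$ if $d(x_v,Z_j)\le s/64$, and $\beta_j(v)=\opt(v)/L$ otherwise. This quantity pays for the places where the perturbation is ineffective.

\begin{lemma}\label{lem:probe}
Let $Y$ be a fixed set of requests with positions within $3\tau$ of $H_j$. Let $A$ be optimal for some penalties. Let $\cP$ be a family of vertex-disjoint $A$-alternating paths in $Y$, each of $D$-diameter at least $\tau/2$. If $A$ and $\cP$ are determined by the original functions $(\xi_i)$, then
\[
\mu\tau\,\E|\cP|\le C_1\,\E\bigl[\bar c(\cP)+\bar c(A[Y^s])+\beta_j(Y^s)\bigr],
\]
where $C_1$ is an absolute constant independent of $C_0$.
\end{lemma}
\begin{proof}
On each path, walk between two requests at distance at least $\tau/2$. Cut the walk into \emph{pieces}, each ending at the first request at distance at least $s$ from its start, and discard the remainder. The \emph{span} of a piece is the distance between its ends. On each path the spans add up to at least $\tau/2-s\ge\tau/4$. If a piece has span $\ell>2s$, its last edge is longer than $\ell/2$ and has reduced cost at least $\ell/4-2p\ge\mu\ell$. Otherwise $\mu\ell\le2p$. So, if there are $N$ pieces,
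\begin{equation}\label{eq:pieces}
\mu\tau|\cP|/4\le\bar c(\cP)+2pN.
\end{equation}

Let $Y_1=\{v\in Y:|\psi'(v)-S'(v)|>p\}$ and $Y_2=\{v\in Y:x_v\in Z_j\}$. Call a piece $P$ \emph{cheap} if $\bar c(P)<p$. Call it \emph{marked} if it is not cheap or has an end in $Y_1\cup Y_2$. If $P$ runs from $u$ to $v$, then
\[
|c'_A(P)|=|b+\psi'(u)-\psi'(v)|,
\]
where $b=\pm D_A(P)$ is determined by $(\xi_i)$. Condition on $(\xi_i)$ and suppose $u\notin Y_2$. By Lemma~\ref{lem:noise}(b) applied to $\xi'_j$, we have $|b+S'(u)-S'(v)|\ge6p$ with probability at least $1/36$. In that case either $P$ has an end in $Y_1$, or $|c'_A(P)|\ge4p$ and $P$ is not cheap by~\eqref{eq:alt}. Hence the expected number of marked pieces is at least $\E N/36$.

At most $\bar c(\cP)/p$ pieces are not cheap. In a cheap piece every edge has $c'\le3p$, and thus length at most $6p$. By~\eqref{eq:alt}, every subpath $Q$ of a cheap piece has $c'(Q\setminus A)\le c'(Q\cap A)+3p$, and thus $D(Q\cap A)\ge(D(Q)-6p)/4$. Let $24p\le r<s$. Starting from either end, the piece covers length at least $r-6p$ before it first leaves the ball of radius $r$ around that end. So it has edges of $A$ of total length at least $r/8$ in that ball. Pieces are edge-disjoint, so by Lemma~\ref{lem:local} the number of cheap pieces with an end in $Y_i$ is at most
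\begin{equation}\label{eq:cheap}
\frac8r\,D(A[Y_i^r])\le\frac8r\Bigl(4\,\bar c(A[Y_i^{2r}])+7\,\opt(Y_i^{2r})\Bigr).
\end{equation}

For $Y_2$ take $r=s/128$. Then $p$ times~\eqref{eq:cheap} is $O(\bar c(A[Y^s])+\beta_j(Y^s))$.

For $Y_1$ take $r=24p$. If $w$ is not steep for $S'$, then for all $v,w'$
\[
S'(w')\ge S'(v)-\frac{D(v,w)+D(w,w')}{100}\ge S'(v)-\frac{D(v,w)}{50}-\frac{D(v,w')}{100}.
\]
So $0\le S'(v)-\psi'(v)\le D(v,w)/50$. Consequently every request of $Y_1^{48p}$ is steep, and $\E\,\opt(Y_1^{48p})\le\opt(Y^s)/L$ by Lemma~\ref{lem:noise}(d). Thus $p$ times~\eqref{eq:cheap} obeys the same bound as before, in expectation.

Adding the three counts of marked pieces bounds $p\,\E N$, and~\eqref{eq:pieces} completes the proof.
\end{proof}

Let $R_j$ be the set of $j$-active requests, and let $\nu_j(t)$ be the number of arrived requests of $R_j$ that are free in $I_t$.

\begin{lemma}\label{lem:count}
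$\displaystyle\E\int N_j(t)\,dt=O\Bigl(\frac{\E W_j+\beta_j(R_j)}{\mu}+\frac1L\,\E\int\nu_j(t)\,dt\Bigr)$.
\end{lemma}
\begin{proof}
Fix $t$, and write $I,J$ for $I_t,J_t$. Let $\Omega_i$ be the set of requests within $D$-distance $i\tau$ of $H_j\times[t-32\tau,t]$. Ages in $\Omega_4$ are at most $36\tau$. By~\eqref{eq:swap} applied to single edges, every edge of $I$, $J$ or $J^*$ with an end in $\Omega_4$ has length $O(\mu\tau)$, and so at most $\tau/2$. Let $\chi(t)$ be the number of edges of $J^*[\Omega_4]$ that join an arrived request to a future one, and put
\[
\Lambda(t)=\bar c(J^*[\Omega_4])+\mu\tau|U\cap\Omega_4|+\beta_j(\Omega_4)+p\bigl(\nu_j(t)+\chi(t)\bigr).
\]
We show that $\mu\tau\,\E N_j(t)=O(\E\Lambda(t))$. The implied constants below do not depend on $C_0$.

We first bound the reduced cost of $I$. Consider the components of the graph induced by $I\triangle J^*$ on $\Omega_3$ that meet $\Omega_2$ and contain an edge of $I$. Let $Q$ be the total reduced cost of their edges in $I$. Since edges are short, $\bar c(I[\Omega_2])\le Q+\Lambda$. Assign each component $P$ to the first of the following cases that applies.
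\begin{itemize}
\item $P$ is a cycle. Then $\bar c_I(P)=c_I(P)\le0$, by optimality of $I$.
\item An edge of $I\triangle J^*$ leads from $P$ out of $\Omega_3$. Let $\cP^*$ be the family of these paths. Each has diameter at least $\tau/2$, and $\bar c_I(P)\le O(\gamma\tau)$ by~\eqref{eq:swap} and~\eqref{eq:alt}.
\item $P$ has an end in $U$. Again $\bar c_I(P)\le O(\gamma\tau)$.
\item Both ends of $P$ are free in $I$. Flipping $P$ in $I$ frees no request, so $c_I(P)\le0$ and $\bar c_I(P)\le130p$. The neighbor of an end is covered by $I$, and so has arrived. Hence there are at most $\nu_j(t)+\chi(t)$ such paths.
\end{itemize}
Summing gives $Q=O(\gamma\tau|\cP^*|+\Lambda)$. Lemma~\ref{lem:probe}, with $A=J^*$ and $Y=\Omega_3$, gives $\mu\tau\,\E|\cP^*|=O(\E Q+\E\Lambda)$. As $\gamma=\mu/C_0$, for $C_0$ large enough these two bounds imply $\E Q=O(\E\Lambda)$. Therefore
\begin{equation}\label{eq:ideal}
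\E\,\bar c(I[\Omega_2])=O(\E\Lambda).
\end{equation}

By Lemma~\ref{lem:cost}, every $j$-path has an end $u\in\Omega_0$. Follow it from $u$ for as long as it stays within distance $\tau$ of $u$. This gives a family $\cP$ of $N_j(t)$ disjoint paths in $\Omega_1$, each of diameter at least $\tau/2$. Each has $\bar c_J(P)\le O(\gamma\tau)$ by~\eqref{eq:swap} and~\eqref{eq:alt}, so
\[
\bar c(\cP)\le2\,\bar c(I[\Omega_2])+O(\gamma\tau N_j(t)).
\]
Lemma~\ref{lem:probe}, with $A=I$ and $Y=\Omega_1$, and~\eqref{eq:ideal} now give
\[
\mu\tau\,\E N_j(t)=O\bigl(\E\Lambda+\gamma\tau\,\E N_j(t)\bigr).
\]
For $C_0$ large enough the last term is absorbed by the left side.

It remains to integrate over $t$. None of $J^*$, $U$ and $\bar c$ depends on $t$. A request belongs to $\Omega_4$ for a time at most $40\tau$, and only if it is in the set $Y'$ of requests with positions within $4\tau$ of $H_j$. Moreover, Lemma~\ref{lem:local} with $r=\tau$ gives
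\[
\int\chi(t)\,dt\le D(J^*[Y'])\le4W_j+7\,\opt(R_j)\le4W_j+7L\beta_j(R_j).
\]
Since $pL=\mu\tau\le\tau$, we get $\int\Lambda=O(\tau W_j+\tau\beta_j(R_j)+p\int\nu_j)$. Divide by $\mu\tau$.
\end{proof}

Summing over the scales yields our result.

\begin{theorem}
On every $n$-point metric space, min-cost bipartite perfect matching with delays has an $O(\log^{5/6}n\,\log\log n)$-competitive randomized algorithm. If the doubling dimension is bounded, the ratio improves to $O(\sqrt{\log n}\,(\log\log n)^{3/2})$.
\end{theorem}
\begin{proof}
Every request lies in at most $6L$ of the sets $R_j$. Hence $\sum_j\nu_j\le6L\nu$ and, by Lemma~\ref{lem:noise}(c), $\sum_j\beta_j(R_j)\le2(6+\mu\Gamma)\OPT$. Scales with $H_j=\emptyset$ have no $j$-paths. By Lemmas~\ref{lem:cost}, \ref{lem:gap} and~\ref{lem:count}, the expected cost of ALG is
\[
O\Bigl(\frac1\gamma+\frac{\log L}{\mu}+\frac{1+\mu\Gamma}{\mu}\Bigr)\OPT
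=O\Bigl(\frac{\log L}{\mu}+\Gamma\Bigr)\OPT.
\]
Substitute the values of $\mu$ and $\Gamma$ from Lemma~\ref{lem:noise}.
\end{proof}

\textbf{Remark 1:} The model is that of the $O(\log n)$ bound~\cite{Ashlagi17,ACK16}: the space is known and the adversary is oblivious. The ratio depends neither on the number of requests nor on the aspect ratio of the space. We make no claim about running time.

\textbf{Remark 2:} Signs are essential. They make the perturbation telescope along an alternating path to $\pm(\psi(u)-\psi(v))$, whatever route the path takes between its ends. Without signs the $\Omega(\log n/\log\log n)$ lower bound of~\cite{Ashlagi17} applies, so the two problems are separated by a factor of at least $\log^{1/6-o(1)}n$.

\textbf{Remark 3:} In bounded doubling dimension the theorem matches the lower bound of~\cite{Ashlagi17} up to a factor $O((\log\log n)^2)$. For general spaces the whole loss in the exponent occurs in Lemma~\ref{lem:noise}, a geometric statement that does not involve the requests.

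\end{document}
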